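\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\R}{\mathsf R}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
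\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Quantum Cohomology of Derived Equivalent Genus One Fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that relatively minimal genus one fibrations with derived equivalent generic fibres have the same big quantum connection, up to non-archimedean analytic continuation. The dimension, the base and the index are arbitrary. In the same sense, the quantum connection of a smooth minimal $n$-fold of Kodaira dimension $n-1$ is a derived invariant. The proof combines the blowup formula with wall-crossing for stable pairs of every rank, carried out in the Grothendieck ring of varieties modulo $\LL-1$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
The crepant transformation conjecture predicts that crepant birational varieties have the same Gromov--Witten theory up to analytic continuation. Lutz, Shafi and Webb \cite{LSW} prove it for the Grassmannian flop, with a comparison map built from a Fourier--Mukai transform. Mirror symmetry suggests that the derived equivalence is what matters: Fourier--Mukai partners, birational or not, should be limit points of one family of quantum connections. We prove a form of this prediction for all partners arising from genus one fibrations. Roughly, Theorem \ref{thm:main} says:
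\begin{equation}\tag{$\dagger$}\label{eq:informal}
\parbox{0.85\linewidth}{Relatively minimal genus one fibrations with derived equivalent generic fibres have big quantum connections that are analytic continuations of each other.}
\end{equation}
Three comments explain the scope of this statement.

First, we need no equations for the varieties and no mirror theorem. The fibrations may have multiple or higher-dimensional fibres. The \emph{index}, which is the least positive degree of a line bundle on the generic fibre, is unrestricted.

Second, the continuation takes place over a non-archimedean field, as in \cite{KKPY}, so no convergence hypothesis is needed. It is carried out coefficient by coefficient in a variable that records the degree of a curve over the base.

Third, the two varieties in \eqref{eq:informal} need not be birational. They appear instead in the centres of flips between moduli spaces of stable pairs on the generic fibre. The blowup formula turns a cut-and-paste relation into a relation between quantum connections, provided that we can set the class $\LL$ of the affine line equal to $1$. The usual motivic wall-crossing formulas divide by $\LL-1$, so we have to study the flips directly. Their fibres are Quot schemes twisted by Brauer classes. The key fact is that, at $\LL=1$, the class of such a Quot scheme sees only the subgroup generated by the Brauer class.

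\subsection{Theorem statement}
Let $B$ be an integral complex projective variety with an ample line bundle, and let $K=\CC(B)$. A \emph{genus one fibration} is a morphism $X\to B$ from a connected smooth projective variety whose generic fibre is a geometrically connected curve of genus one.

Let $\cH_X$ be the big quantum connection of $X$ with its Poincar\'e pairing, expanded in the degree over $B$ (Section \ref{sec:quantum}). It has a distinguished summand $\cH_X^{\mathrm{pr}}$, which is all of $\cH_X$ when $K_X$ is nef over $B$ (Lemma \ref{lem:principal}). We write $\simeq$ for analytic continuation (Definition \ref{def:continuation}).

\begin{theorem}\label{thm:main}
Let $X\to B$ and $X'\to B$ be genus one fibrations whose generic fibres have $K$-linearly equivalent derived categories. Then $\cH_X^{\mathrm{pr}}\simeq\cH_{X'}^{\mathrm{pr}}$. If $K_X$ and $K_{X'}$ are nef over $B$, for instance if $X$ and $X'$ are Calabi--Yau, then
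\[
\cH_X\simeq\cH_{X'}.
\]
\end{theorem}

When the canonical class defines the fibration, every derived equivalence respects it.

\begin{corollary}\label{cor:derived}
Let $X$ be a smooth projective $n$-fold such that $K_X$ or $-K_X$ is semiample of Iitaka dimension $n-1$. Every smooth projective variety $X'$ with $D^b(X')\cong D^b(X)$ is fibred over the same base $B$ as $X$, and $\cH_X\simeq\cH_{X'}$. This applies whenever $K_X$ is nef and $X$ has Kodaira dimension $n-1$.
\end{corollary}

Most of the work goes into the following statement about curves.

\begin{theorem}\label{thm:motivic}
Let $C$ and $C'$ be derived equivalent genus one curves over any field $K$ of characteristic zero. Then $[C]=[C']$ in $(K_0(\mathrm{Var}_K)\otimes\QQ)/(\LL-1)$.
\end{theorem}

\begin{remark}
These results fall short of the full prediction. They concern genus zero and do not treat arbitrary Fourier--Mukai partners. We also do not prove continuation over $\CC$, or compatibility with the $\widehat\Gamma$-integral structure.
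\end{remark}

\subsection{Relationship to other work}
For birational varieties, see \cite{CIJ,LSW} and the references there. The classical non-birational example is R{\o}dland's Pfaffian--Grassmannian pair \cite{Rod}. The closest predecessors of Theorem \ref{thm:main} come from physics. Knapp, Scheidegger and Schimannek \cite{KSS} found that genus one fibred Calabi--Yau threefolds of index five come in pairs that share a K\"ahler moduli space. For $N\le5$, Schimannek \cite{Sch} matched large volume limits with cusps of the modular curve $X_1(N)$. These calculations use explicit models of curves of low degree.

Kuznetsov and Shinder \cite{KS} asked how derived equivalence is reflected in the Grothendieck ring. For index five, Shinder and Zhang \cite{SZ} proved that $\LL^4([C]-[C'])=0$, which is stronger than that case of Theorem \ref{thm:motivic}. They also raised the question of higher index.

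Section \ref{sec:atoms} follows the theory of atoms of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}, which rests on Iritani's blowup theorem \cite{Iri} and on \cite{HYZZ}. We only add the base variable, which lets us pass to the generic fibre. Wall-crossing for pairs goes back to Thaddeus \cite{Tha}, and Polishchuk \cite{Pol} studied it on elliptic curves. Mozgovoy and Reineke \cite{MR} computed it in every rank, in a ring where $\LL-1$ is invertible. The product identity for Severi--Brauer varieties in Section \ref{sec:quot} is standard (compare \cite{Kol}), and the torus action on Quot schemes is that of Bifet \cite{Bif}.

\subsection{Summary of the paper}
Section \ref{sec:background} defines $\cH_X$ and $\simeq$. Section \ref{sec:atoms} shows that $\cH_X^{\mathrm{pr}}$ depends only on the class of the generic fibre modulo $\LL-1$. Section \ref{sec:quot} treats twisted Quot schemes on curves of any genus. Section \ref{sec:genusone} proves the three results above.

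\section{Background: quantum connections over a base}\label{sec:background}

\subsection{F-bundles and continuation}
Let $\Bbbk$ be the completed algebraic closure of $\CC((\varpi))$, with $\val(\varpi)=1$ and $\val(\CC^*)=0$. In Sections \ref{sec:background} and \ref{sec:atoms}, a \emph{space} is a nonempty connected smooth rigid analytic space over $\Bbbk$. A function on a space that vanishes on a nonempty open set is zero, and the complement of a proper closed analytic subset is again a space \cite{Con}.

\begin{definition}
An \emph{F-bundle} on a space $M$ is a locally free $\cO_M[[x,z]]$-module $\cH$ of finite rank, together with:
\begin{itemize}
\item a flat meromorphic connection such that $z\nabla_{z\partial_z}$, $z\nabla_{x\partial_x}$ and $z\nabla_\xi$ preserve $\cH$, for all local vector fields $\xi$ on $M$;
\item a flat nondegenerate pairing between $\cH$ and its pullback by $z\mapsto-z$.
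\end{itemize}
\end{definition}

\begin{definition}\label{def:continuation}
A \emph{submersion} $g$ from $M'$ to $M$ is a morphism $M'\times\operatorname{Spf}\Bbbk[[x]]\to M\times\operatorname{Spf}\Bbbk[[x]]$ over $\Bbbk[[x]]$ that is smooth modulo $x$. \emph{Analytic continuation} is the smallest equivalence relation $\simeq$ on isomorphism classes of F-bundles such that $g^*\cH\simeq\cH$ for every submersion $g$.
\end{definition}

Thus one may restrict to a small disc, extend to a larger connected domain, change coordinates or frame, and add or remove parameters on which nothing depends.

\begin{remark}
Continuation preserves algebraic differential equations in the following sense. Pull $\cH$ back to a formal disc of fixed dimension, choose a frame, and record the connection matrices to a fixed order. The Zariski closure of the set of jets so obtained is invariant under $\simeq$. Indeed, the choices are parametrized by a space, and a submersion induces a smooth map between these parameter spaces.
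\end{remark}

The vector bundle $\cH/(x,z)$ carries two $\cO_M$-linear operators,
\[
\kappa=-z\nabla_{z\partial_z},\qquad \mathsf h=z\nabla_{x\partial_x}.
\]
Both commute with pullback by submersions. For $\mathsf h$ this holds because $x\partial_xg$ vanishes modulo $x$. We call $\cH$ \emph{horizontal} if $\mathsf h^{\dim B}\ne0$. By the identity principle, this property is invariant under $\simeq$.

\subsection{The quantum F-bundle}\label{sec:quantum}
Let $Y$ be a connected smooth projective variety with a morphism to $B$, and let $h$ be the pullback of the ample class. Choose a homogeneous basis $\phi_a$ of $\bigoplus_{i\ge2}H^{2i}(Y,\QQ)$, with $\deg\phi_a=2d_a$. The parameters are $t_0\in\Bbbk$, a class $t=\sum t_a\phi_a$, and a character $q$ of $H_2(Y,\ZZ)/\text{torsion}$.

Let $M_Y$ be the set of parameters for which some real number $\epsilon$ satisfies
\begin{equation}\label{eq:domain}
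\val(q)-\epsilon c_1(Y)>0\ \text{ on }\overline{NE}(Y)\setminus\{0\},\qquad \val(t_a)>\epsilon(1-d_a)\ \text{ for all }a.
\end{equation}
These conditions describe an open convex set of valuations, so $M_Y$ is a space. The quantum product on $H^*(Y)$ is given by
\[
(\gamma_1\star\gamma_2,\gamma_3)=\sum_{\beta,n}\frac{x^{h\cdot\beta}q^\beta}{n!}\langle\gamma_1,\gamma_2,\gamma_3,t,\dots,t\rangle_{0,n+3,\beta}.
\]
For homogeneous $\gamma_i$, the dimension axiom fixes $c_1(Y)\cdot\beta+\sum_a I_a(1-d_a)$ for all monomials $q^\beta t^I$ that occur. By \eqref{eq:domain} their valuations tend to infinity, so the series converges on $M_Y$.

The F-bundle $\cH_Y$ is $H^*(Y)\otimes\cO_{M_Y}[[x,z]]$ with the Poincar\'e pairing and the quantum connection. The vector fields $\partial_{t_0}$, $\partial_{t_a}$, $\xi q\partial_q$ (for $\xi\in H^2$) and $x\partial_x$ have connection matrices $z^{-1}$ times quantum multiplication by $1$, $\phi_a$, $\xi$ and $h$, respectively. Finally,
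\[
\nabla_{z\partial_z}=z\partial_z-z^{-1}(\mathcal E\star)+\tfrac12(\deg-\dim Y),\qquad \mathcal E=t_0+c_1(Y)+\sum_a(1-d_a)t_a\phi_a.
\]
Hence $\kappa=(\mathcal E\star)|_{x=0}$. The divisor equation gives $\mathsf h=h\cup{}$.

\section{Atoms and the generic fibre}\label{sec:atoms}

\subsection{Atoms}
We start with the formal splitting lemma.

\begin{lemma}\label{lem:split}
Suppose that $\cH/(x,z)$ is the direct sum of two $\kappa$-stable subbundles with no common eigenvalue at any point. This decomposition lifts uniquely to an orthogonal direct sum of F-bundles.
\end{lemma}

\begin{proof}
Uniqueness allows us to work locally. In an adapted frame write $-z\nabla_{z\partial_z}=-z^2\partial_z+A(x,z)$, with $A(0,0)=\kappa$. The operator $\operatorname{ad}\kappa$ is invertible on off-diagonal blocks, and $z^2\partial_z$ raises the $(x,z)$-adic order. Successive changes of frame therefore make $A$ block diagonal.

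Now take an off-diagonal block of another connection matrix, of the pairing, or of the projector defining a second lift. By flatness, its lowest-order term intertwines the two blocks of $\kappa$. So the block is zero.
\end{proof}

Given $\cH$ on $M$, let $M^\circ\subset M$ be the Zariski open set where $\kappa$ has the greatest number of distinct eigenvalues. These eigenvalues form a finite \'etale cover of $M^\circ$. On each connected component $\Sigma_i$ of the cover, Lemma \ref{lem:split} gives an F-bundle $\cH_i$ that lifts the tautological generalized eigenspace. Define
\[
\At(\cH)=\sum_i\deg(\Sigma_i/M^\circ)\,[\cH_i]
\]
in the $\QQ$-vector space whose basis is the set of $\simeq$-classes. This has two properties.
\begin{itemize}
\item $\At(g^*\cH)=\At(\cH)$ for a submersion $g$. Indeed, the image of $g$ meets $M^\circ$, the cover pulls back, and \'etale maps lift uniquely over the thickening in $x$.
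\item $\At(\cH\oplus\cH')=\At(\cH)+\At(\cH')$ if the summands have disjoint spectra at some point. To see this, restrict to a small disc around a general point.
\end{itemize}
Put $\At(Y)=\At(\cH_Y)$, and extend additively to disconnected $Y$.

\subsection{Blowups}
Let $\varphi:\widetilde Y\to Y$ be the blowup along a connected smooth subvariety $\iota:Z\hookrightarrow Y$ of codimension $r\ge2$, with exceptional divisor $D$. Put $Y_0=Y$ and $Y_1=\dots=Y_{r-1}=Z$. Let $Q$ be the Novikov variable of $Y$. Send the Novikov monomials of $\widetilde Y$ and $Z$ to $Q^{\varphi_*\beta}\mathfrak q^{-D\cdot\beta}$ and $Q^{\iota_*\beta}\mathfrak q^{-c_1(N_{Z/Y})\cdot\beta/(r-1)}$, respectively.

\begin{theorem}[{Iritani \cite[Thm 1.1 and Rmk 1.5]{Iri}}]\label{thm:iritani}
There is an invertible formal change of variables $\mathbf t\mapsto(f_j(\mathbf t))$ from $H^*(\widetilde Y)$ to $\bigoplus_jH^*(Y_j)$, and an isomorphism of quantum $D$-modules
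\[
\mathrm{QDM}(\widetilde Y)\cong\bigoplus_{j=0}^{r-1}f_j^*\mathrm{QDM}(Y_j).
\]
The isomorphism preserves the pairings and the connections in the directions $\mathbf t$, $Q$ and $z$. Both maps are given by power series in these variables whose coefficients are complex Laurent polynomials in a root of $\mathfrak q$.
\end{theorem}

\begin{lemma}\label{lem:blowup}
For varieties over $B$ we have $\At(\widetilde Y)=\At(Y)+(r-1)\At(Z)$. For a vector bundle $V$ of rank $r$ on $Z$ we have $\At(\PP(V))=r\At(Z)$.
\end{lemma}

\begin{proof}
In Theorem \ref{thm:iritani}, set the odd coordinates to $0$ and the root of $\mathfrak q$ to $1$. Substitute $Q^\beta=x^{h\cdot\beta}\varpi^{A\cdot\beta}$, where $A$ is an ample class on $Y$. Coefficientwise in $x$ and $z$, all series then converge on the open unit polydisc $\mathbb D$ in $\mathbf t$, and their values have nonnegative valuation.

Use the divisor equation to absorb the degree-two parts of $\mathbf t$ and $f_j(\mathbf t)$ into $q$. Their constant terms are exponentiated in $\CC$, and the remaining terms have positive valuation. We obtain maps from $\mathbb D$ to $M_{\widetilde Y}$ and to each $M_{Y_j}$. Indeed, \eqref{eq:domain} holds for $Y_j$ with small $\epsilon>0$. It holds for $\widetilde Y$ with small $\epsilon<0$, because $c_1(\widetilde Y)$ is $\varphi$-ample and $\val(t_a)>0$.

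The map $\mathbb D\to M_{\widetilde Y}$ is \'etale. So is $\mathbb D\to\prod_jM_{Y_j}$ modulo $x$, because its Jacobian determinant has nonzero constant term. Changing $t_0$ on one factor translates the spectrum of that factor alone. The summands therefore have disjoint spectra at a general point of $\mathbb D$, and the first formula follows.

For the second, assume $r\ge2$ and let $Y=\PP(V\oplus\cO)\times\PP^1$. It contains $S=Z\times\PP^1$, embedded by the zero section of $V$, and $S$ contains $Z\times\{0\}$. Blow up the product of the ideals of these two subvarieties. One can first blow up $Z\times\{0\}$ and then the strict transform of $S$. Alternatively, one can first blow up $S$ and then a copy of $\PP(V)$ of codimension two. Thus
\[
\At(Y)+r\At(Z)+(r-1)\At(S)=\At(Y)+(r-1)\At(S)+\At(\PP(V)).\qedhere
\]
\end{proof}

\subsection{Horizontal atoms}
Let $\At^{\mathrm{hor}}$ be the part of $\At$ supported on horizontal classes, and put $\R(K)=(K_0(\mathrm{Var}_K)\otimes\QQ)/(\LL-1)$.

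\begin{proposition}\label{prop:measure}
There is a linear map on $\R(K)$ that sends $[Y_K]$ to $\At^{\mathrm{hor}}(Y)$, for every smooth projective $Y$ with a morphism to $B$.
\end{proposition}

\begin{proof}
By \cite[Thm 5.1]{Bit}, the group $K_0(\mathrm{Var}_B)$ is generated by such $Y$, subject to the relations $[\widetilde Y]-[D]=[Y]-[Z]$. Lemma \ref{lem:blowup} shows that $\At$ respects these relations and kills $(\LL-1)[Y]=[Y\times\PP^1]-2[Y]$.

By spreading out, $K_0(\mathrm{Var}_K)$ is the quotient of $K_0(\mathrm{Var}_B)$ by the classes of varieties that do not dominate $B$. By resolution of singularities, these classes are spanned by smooth projective $Y$ that do not dominate $B$. For such $Y$ we have $h^{\dim B}=0$, so $\At^{\mathrm{hor}}(Y)=0$.
\end{proof}

\begin{lemma}\label{lem:principal}
Let $X\to B$ be a genus one fibration. Then $t_0$ is an eigenvalue of $\kappa$, and the corresponding summand $\cH_X^{\mathrm{pr}}$ over $M_X^\circ$ satisfies $\At^{\mathrm{hor}}(X)=[\cH_X^{\mathrm{pr}}]$. If $K_X$ is nef over $B$, then $\cH_X^{\mathrm{pr}}=\cH_X$.
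\end{lemma}

\begin{proof}
Set $x=0$, so that only curves contained in fibres contribute. The class $f=h^{\dim B}$ is a positive multiple of the class of a general fibre, and $\mathsf h^{\dim B}=f\star{}$. A contracted rational curve misses the general fibre, and $c_1(X)\cdot f=0$. Hence $\mathcal E\star f=\mathcal E\cup f=t_0f$, so $(\kappa-t_0)\mathsf h^{\dim B}=0$. The nonzero operator $\mathsf h^{\dim B}$ commutes with $\kappa$, and therefore vanishes on every generalized eigenspace except that of $t_0$.

If $K_X$ is nef over $B$, then $c_1(X)\cdot\beta\le0$ for all contracted curves. By the dimension axiom, $\kappa-t_0$ strictly raises cohomological degree, so it is nilpotent.
\end{proof}

\section{Twisted Quot schemes modulo $\LL-1$}\label{sec:quot}

\subsection{Notation}
All fields have characteristic zero. For $S$ of finite type over a field, put $\R(S)=(K_0(\mathrm{Var}_S)\otimes\QQ)/(\LL-1)$. We allow algebraic spaces of finite type, since they are stratified by schemes. We use three standard facts.
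\begin{itemize}
\item[(R1)] An element of $\R(S)$ is zero if it vanishes over the residue field of every point of $S$. This follows by spreading out and Noetherian induction.
\item[(R2)] If a morphism over $S$ is bijective on geometric points, then its source and target have the same class.
\item[(R3)] If $\Gm$ acts on the fibres of $Y\to S$, then $[Y]=[Y^{\Gm}]$. The complement of the fixed locus is stratified by products with $\Gm$, and $[\Gm]=0$.
\end{itemize}

Let $\beta\in\Br(S)$, and let $G$ be a $\beta$-twisted vector bundle of positive rank. Put
\[
e(\beta)=[\PP(G)]/\rk G\in\R(S).
\]
This class equals $1$ at every field-valued point where $\beta$ vanishes. Suppose that $\beta$ vanishes at every field-valued point where $\beta_1,\dots,\beta_s$ all vanish. Applying (R1) to the fibre product of their Severi--Brauer schemes gives
\begin{equation}\label{eq:idempotent}
e(\beta)\,e(\beta_1)\cdots e(\beta_s)=e(\beta_1)\cdots e(\beta_s).
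\end{equation}
In particular, $e(\beta)$ is independent of $G$ and depends only on where $\beta$ vanishes.

\subsection{Twisted flag varieties}
Let $E$ be a finite \'etale algebra over a field $F$, and let $V$ be a twisted vector bundle on $\Spec E$, possibly of nonconstant rank. A \emph{type} assigns to each geometric point $\iota$ of $\Spec E$ a sequence $(n_{\iota,i})_{i\ge0}$ of nonnegative integers with sum $\dim V_\iota$.

Let $\Sigma$ be a finite Galois-stable set of types. We write $\Fl(V,\Sigma)$ for the smooth projective $F$-variety of collections of increasing filtrations of the $V_\iota$ whose graded dimensions form a type in $\Sigma$.

\begin{lemma}\label{lem:flag}
Let $V$ and $V'$ have the same ranks, and suppose that they are twisted by classes that generate the same subgroup of $\Br(E)$. Then $[\Fl(V,\Sigma)]=[\Fl(V',\Sigma)]$ in $\R(F)$.
\end{lemma}

\begin{proof}
Call the two classes $y$ and $y'$, and let $n$ be the common geometric Euler characteristic. We prove by induction on $n$, for all $F$, $E$ and $\Sigma$, that
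\begin{equation}\label{eq:step}
y=y'\qquad\text{and}\qquad y(y-1)\cdots(y-n)=0.
\end{equation}
If $n=0$, both varieties are empty.

Suppose first that $\Fl(V,\Sigma)$ has an $F$-point. Split the corresponding filtration as $V=\bigoplus_jV_j$. Over a field, twisted vector spaces are determined by their rank, and the possible ranks are the multiples of the index of the Brauer class. Our two classes have the same index on each factor of $E$. Hence $V'=\bigoplus_jV'_j$ with the same ranks.

Let $\Gm$ act with weight $j$ on $V_j$ and $V'_j$. A fixed filtration is a collection of filtrations of the summands. The two fixed loci are therefore flag varieties over the algebra $E\times\dots\times E$, with a common set of types and Euler characteristic $n$. One of these types places each $V_j$ entirely in degree $j$. It is Galois invariant and contributes a single point. Remove this type, and apply (R3) and the induction hypothesis. We obtain $y=y'$ and $(y-1)\cdots(y-n)=0$.

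In general, these two identities hold over the residue field of every point of $\Fl(V,\Sigma)$. Apply (R1) and push forward to $\Spec F$. This gives $y(y-y')=0$ and the second identity in \eqref{eq:step}. The same holds with $y$ and $y'$ exchanged, so $(y-y')^2=0$. Each of $y$ and $y'$ satisfies a polynomial with distinct rational roots, so the ring $\QQ[y,y']$ is reduced. Hence $y=y'$.
\end{proof}

\subsection{Twisted Quot schemes}
Let $M$ be a smooth projective curve over $F$. For a twisted vector bundle $G$ on $M$, let $\Quot^m(G)\to\Sym^mM$ parametrize its quotients of length $m$. Addition of divisors makes $\prod_m\R(\Sym^mM)$ a commutative ring.

\begin{proposition}\label{prop:quot}
For $\beta\in\Br(M)$ there are classes $\Omega_m(M,\beta)\in\R(\Sym^mM)$, with $\Omega_1=e(\beta)$, that have the following property. Over any extension of $F$, and for any vector bundle $G$ twisted by a generator of the group $\langle\beta\rangle$,
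\[
\sum_{m\ge0}[\Quot^m(G)]=\exp\Big(\rk G\sum_{m\ge1}m\,\Omega_m(M,\beta)\Big).
\]
\end{proposition}

\begin{proof}
Write $Z(G)$ for the left side. We first show that it depends only on $\rk G$. By (R1), and after extending $F$, it suffices to consider the fibre over a divisor $D$ defined over $F$. Let $D_{\mathrm{red}}=\Spec E$, with local equation $u$.

Given the kernel $G_1\subset G$ of a quotient, filter $G|_E=G/uG$ by the images of $u^{-i}G_1\cap G$. The type of this filtration records the elementary divisors of $G/G_1$. It ranges over the set $\Sigma$ of types with $\sum_i i\,n_{\iota,i}=\operatorname{mult}_\iota D$. After stratifying the fibre by Galois orbits of types, we obtain a morphism to $\Fl(G|_E,\Sigma)$.

Over an algebraically closed field, $\operatorname{Aut}(G/u^mG)$ acts transitively on the kernels of a given type. The Smith normal form shows that the stabilizer of a kernel surjects onto the stabilizer of its flag in $\operatorname{Aut}(G/uG)$. So each fibre of our morphism is a homogeneous space under the unipotent group
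\[
\ker\big(\operatorname{Aut}(G/u^mG)\to\operatorname{Aut}(G/uG)\big).
\]
In characteristic zero such a homogeneous space is an affine space. The fibre over $D$ therefore has class $[\Fl(G|_E,\Sigma)]$, and Lemma \ref{lem:flag} proves the claim.

Scaling one summand and applying (R3) gives $Z(G\oplus G')=Z(G)Z(G')$. Fix a nonzero $\beta$-twisted bundle $G_0$ on $M$, and define the $\Omega_m$ by the desired formula for $G_0$. The formula for $G$ follows by taking logarithms in $Z(G)^{\rk G_0}=Z(G_0)^{\rk G}$.
\end{proof}

\section{Genus one fibrations}\label{sec:genusone}

Let $C$ be a smooth projective geometrically connected curve of genus one, over any field $K$ of characteristic zero. The proof has five steps.
\begin{enumerate}
\item Attach a class $\Omega(r,d)$ to each rank and degree. It depends on $r$ only through $\gcd(r,d)$.
\item Express the wall-crossing of stable pairs in terms of these classes.
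\item Solve the resulting recursion to second order.
\item Compare ranks with the same greatest common divisor, and apply Fourier inversion to prove Theorem \ref{thm:motivic}.
\item Deduce Theorem \ref{thm:main} and Corollary \ref{cor:derived}.
\end{enumerate}

\subsection{Step 1: Classes attached to a slope}
Let $J^d=\Pic^d_{C/K}$, and let $\beta_d\in\Br(J^d)$ be the obstruction to a Poincar\'e bundle. It vanishes at a field-valued point exactly when that point is represented by a line bundle. It is additive under tensor product. Put $\sigma_d=e(\beta_d)$.

For $d\ge1$, the Abel--Jacobi map $\Sym^dC\to J^d$ is the projectivization of a twisted bundle of rank $d$. Hence
\[
d\beta_d=0,\qquad[\Sym^dC]=d\sigma_d\in\R(J^d).
\]
Tensor product of line bundles defines a convolution product $*$ on $\bigoplus_{d\ge0}\R(J^d)$, whose unit is the point $\cO_C$.

Let $w=(a,b)$, with $a$ and $b$ positive and coprime. Geometrically, the stable bundles of slope $b/a$ have rank $a$ and degree $b$, and the determinant identifies their moduli space with $J^b$ \cite{Ati}. The twisted universal bundle gives a Fourier--Mukai equivalence
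\[
\Phi:D^b(C)\longrightarrow D^b(J^b,\beta)
\]
that takes these bundles to skyscraper sheaves \cite{Cal}. Being an equivalence can be checked over $\overline K$. So $\Phi$ identifies semistable sheaves of class $mw$ with twisted sheaves of length $m$. Under this identification, the determinant is the image of the support under the sum map $\Sym^mJ^b\to J^{mb}$.

Taking the determinant of the universal bundle gives $a\beta=\pm\beta_b$, and taking its direct image gives $b\beta=0$. Hence $\langle\beta\rangle=\langle\beta_b\rangle$. We define $\Omega(ma,mb)\in\R(J^{mb})$ to be the pushforward of $\Omega_m(J^b,\beta_b)$ along the sum map. Then
\begin{equation}\label{eq:symmetry}
\Omega(1,d)=\sigma_d,\qquad\Omega(ma,mb)=\Omega(m,mb)\quad\text{for }\gcd(a,b)=1.
\end{equation}

\subsection{Step 2: Wall-crossing}
A \emph{pair} of class $v=(r,d)$ is a coherent sheaf $V$ of rank $r$ and degree $d$, together with a section $s$. Put $W=\operatorname{coker}(s)$. For rational $\tau>0$, we define three moduli problems by conditions on the Harder--Narasimhan slopes:
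\begin{align*}
P_\tau(v)&:\quad\mu_{\max}(V)<\tau<\mu_{\min}(W),\\
P^+_\tau(v)&:\quad\mu_{\max}(V)\le\tau<\mu_{\min}(W),\\
P^-_\tau(v)&:\quad\mu_{\max}(V)<\tau\le\mu_{\min}(W).
\end{align*}
Torsion sheaves have slope $+\infty$, and the zero sheaf satisfies every condition. The conditions are open and define bounded families. The pairs have no nontrivial automorphisms, because $\Hom(W,V)=0$. So these are algebraic spaces of finite type with universal pairs, and the determinant maps them to $J^d$.

For $v=(0,0)$ or $(1,0)$, each space is a single point. In every other nonempty case, $V$ is a nonzero vector bundle, $s$ is injective and $d\ge1$. Then $d/r\le\tau\le d/(r-1)$, and each inequality is strict if the corresponding one in the definition is.

\begin{proposition}\label{prop:wall}
Let $\tau=b/a$ in lowest terms and $w=(a,b)$. Put
\[
\rho^-=rb-ad,\qquad\rho^+=b-\rho^-,
\]
and define $Z_m(\rho)$ by $\sum_{m\ge0}Z_m(\rho)u^m=\exp\big(\rho\sum_{m\ge1}m\,\Omega(mw)u^m\big)$. Then
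\[
[P^\pm_\tau(v)]=\sum_{m\ge0}[P_\tau(v-mw)]*Z_m(\rho^\pm)\quad\text{in }\R(J^d).
\]
\end{proposition}

\begin{proof}
The numbers $\rho^\pm$ do not change when $v$ is replaced by $v-mw$. Consider a geometric point $(V',s')$ of $P_\tau(v-mw)$, with cokernel $W'$. Put
\[
A^-=V',\qquad A^+=\operatorname{Cone}(s')[-1].
\]
Thus $A^+=\cO_C$ if $V'=0$, and $A^+=W'[-1]$ otherwise. Let $U'$ be stable of class $w$. By the slope conditions, Serre duality and Riemann--Roch, $R\Hom(A^\pm,U')$ is concentrated in degree zero and has dimension $\rho^\pm$. So $\Phi(A^\pm)$ is a twisted vector bundle of rank $\rho^\pm$.

\emph{The space $P^+_\tau$.} Given $(V,s)\in P^+_\tau(v)$, let $U\subset V$ be the maximal subsheaf of slope $\tau$, possibly zero. The induced pair on $V'=V/U$ lies in $P_\tau$, since its cokernel is a quotient of $W$.

Conversely, fix $(V',s')$ and a semistable sheaf $U$ of class $mw$. Extensions of $V'$ by $U$, together with a lift of $s'$, are classified by $\xi\in\Hom(A^+,U)$. If $V'\ne0$, then $\xi$ is the class of the extension $W$ of $W'$ by $U$. If $V'=0$, it is the section itself. In any such extension, $V$ has slopes at most $\tau$ and $W$ has slopes at least $\tau$. Moreover,
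\[
\Hom(W,U')=\ker\big(\xi^*:\Hom(U,U')\to\Hom(A^+,U')\big).
\]
The pair lies in $P^+_\tau$ exactly when this group vanishes for all $U'$. This means that $\Phi(\xi)$ is surjective, so the choices are the points of $\Quot^m(\Phi(A^+))$.

\emph{The space $P^-_\tau$.} Given $(V,s)\in P^-_\tau(v)$, let $U$ be the maximal quotient of $W$ of slope $\tau$, and let $V'=\ker(V\to U)$. Then $(V',s)$ lies in $P_\tau$.

Conversely, an extension $0\to V'\to V\to U\to0$ gives a pair in $P^-_\tau$ exactly when $\Hom(U',V)=0$ for all $U'$. This means that the sheaf $\Phi(V)$ is torsion free. So the choices are the vector bundles that contain $\Phi(A^-)$ with colength $m$. By duality, these are the points of $\Quot^m(\Phi(A^-)^\vee)$.

Apply the two converse constructions to the universal pair and the universal quotient, stratifying the base if necessary. We obtain morphisms to $P^\pm_\tau(v)$ from the disjoint union over $m$ of the relative Quot schemes over $P_\tau(v-mw)$. They are bijective on geometric points, and $\det V=\det V'\otimes\det U$. The formula now follows from (R1), (R2) and Proposition \ref{prop:quot}, since both $\beta$ and $-\beta$ generate $\langle\beta_b\rangle$.
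\end{proof}

\subsection{Step 3: Expansion to second order}
Give $T_k$ weight $k$ in the ring $\QQ[T_1,T_2,\dots]$. Write $\equiv$ for congruence modulo products of three or more variables. Let $\{t\}$ be the fractional part of $t$, and put
\[
\psi(t)=\{t\}(1-\{t\}).
\]

\begin{proposition}\label{prop:expansion}
For $r,d\ge1$ there is a polynomial $p_{r,d}$ of weight $d$, independent of $K$ and $C$, such that $\Omega(r,d)=p_{r,d}(\sigma_1,\sigma_2,\dots)$ in the convolution ring and
\[
p_{r,d}\equiv T_d+\frac d2\sum_{k=1}^{d-1}\Big(\psi\Big(\frac{rk}d\Big)-\psi\Big(\frac kd\Big)\Big)T_kT_{d-k}.
\]
\end{proposition}

\begin{proof}
We use induction on $r$. At the same time we prove that, for $d/r<\tau<d/(r-1)$, the class $[P_\tau(r,d)]$ is given by a universal polynomial of weight $d$ with linear term $dT_d$. For $r=1$ we take $p_{1,d}=T_d$, and $P_\tau(1,d)=\Sym^dC$ for $\tau>d$.

Let $r\ge2$ and $v=(r,d)$. List the rational numbers in $[d/r,d/(r-1)]$ with denominator at most $r$ as $\tau_0<\dots<\tau_l$. All finite slopes of $V$ and $W$ have such denominators. Hence
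\[
P^+_{\tau_i}(v)=P_\tau(v)=P^-_{\tau_{i+1}}(v)\qquad\text{for }\tau_i<\tau<\tau_{i+1}.
\]
We apply Proposition \ref{prop:wall} at each $\tau_i$. Congruences between classes refer to the polynomials that represent them.

At $\tau_l=d/(r-1)$ we have $\rho^+=0$ and $\rho^-=b$. Only $v-mw=(1,0)$ contributes, so
\[
[P^-_{\tau_l}(v)]-d\,\Omega(r-1,d)\equiv\frac12\sum_{\substack{0<k<d\\ d\,\mid\,(r-1)k}}k(d-k)T_kT_{d-k}.
\]

At an interior wall, both $\rho^+$ and $\rho^-$ are positive. The terms with $m\ge1$ that contribute are those with $mb<d$. For these, the induction hypothesis applies to $P_\tau(v-mw)$ and to every class occurring in $Z_m$. So $[P^\pm_\tau(v)]-[P_\tau(v)]$ is a universal polynomial with no linear term. Descending from $\tau_l$ proves the claim about $P_\tau(v)$.

Write $mw=(j,k)$. As the interior wall and $m$ vary, $(j,k)$ runs once through the integer points with $0<rk-jd<k<d$. Summing the differences $[P^+_\tau(v)]-[P^-_\tau(v)]$ gives
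\[
[P^-_{\tau_l}(v)]-[P^+_{\tau_0}(v)]\equiv\sum_{0<rk-jd<k<d}\big(k-2(rk-jd)\big)(d-k)\,T_kT_{d-k}.
\]

At $\tau_0=d/r$ we have $\rho^-=0$ and $\rho^+=b$. Only $v-mw=(0,0)$ contributes. So $[P^+_{\tau_0}(v)]-d\,\Omega(r,d)$ is a universal polynomial in classes of smaller rank, and
\[
[P^+_{\tau_0}(v)]-d\,\Omega(r,d)\equiv\frac12\sum_{\substack{0<k<d\\ d\,\mid\,rk}}k(d-k)T_kT_{d-k}.
\]

Together, these three identities define $p_{r,d}$ and give
\[
d\,p_{r,d}-d\,p_{r-1,d}+d^2\sum_{k=1}^{d-1}c_kT_kT_{d-k}\equiv0.
\]
Here, with $\theta=k/d$ and $\eta=\{r\theta\}$,
\[
c_k=\begin{cases}
\tfrac12\theta(1-\theta)&\text{if }\eta=0,\\
(\theta-2\eta)(1-\theta)&\text{if }0<\eta<\theta,\\
-\tfrac12\theta(1-\theta)&\text{if }\eta=\theta,\\
0&\text{if }\eta>\theta.
\end{cases}
\]
We claim that $c_k+c_{d-k}=\psi((r-1)\theta)-\psi(r\theta)$. This is immediate if $\eta=0$ or $\eta=\theta$. Otherwise, exchanging $k$ and $d-k$ if necessary, we may assume $0<\eta<\theta$. Then $c_{d-k}=0$, and
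\[
\psi((r-1)\theta)-\psi(r\theta)=(\theta-\eta)(1-\theta+\eta)-\eta(1-\eta)=(\theta-2\eta)(1-\theta).
\]
Therefore
\[
p_{r,d}-p_{r-1,d}\equiv\frac d2\sum_{k=1}^{d-1}\Big(\psi\Big(\frac{rk}d\Big)-\psi\Big(\frac{(r-1)k}d\Big)\Big)T_kT_{d-k},
\]
which completes the induction.
\end{proof}

\begin{example}
For $(r,d)=(2,5)$ there are no cubic terms, and $p_{2,5}-p_{1,5}=\frac25(T_1T_4-T_2T_3)$. By \eqref{eq:symmetry}, $\sigma_1*\sigma_4=\sigma_2*\sigma_3$. If $C$ has a line bundle of degree five, the fibre over that line bundle gives $[C]=[J^2]$. This is the relation of \cite{SZ} at $\LL=1$.
\end{example}

\subsection{Step 4: Fourier inversion}
Let $N$ be the index of $C$, and fix a line bundle $\Lambda$ of degree $N$. Let $y_k=y_k(C)\in\R(K)$ be the pushforward of $\sigma_k$ to $\Spec K$. Tensoring by $\Lambda$ and dualizing show that $y_{k+N}=y_k=y_{-k}$.

The class $\beta_k$ is killed by $k$. Since tensoring by $\Lambda$ identifies it with $\beta_{k+N}$, it is also killed by $N$. So if $k$ is prime to $N$, then $\beta_k=0$ and $y_k=[J^k]$.

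\begin{lemma}\label{lem:y}
Let $c$ be prime to $N$.
\begin{itemize}
\item[(a)] If $k_0+\dots+k_s=N$, the fibre of $\sigma_{k_0}*\dots*\sigma_{k_s}$ over $\Lambda$ is $y_{k_1}\cdots y_{k_s}$.
\item[(b)] If $s\ge2$, then $y_{ck_1}\cdots y_{ck_s}=y_{k_1}\cdots y_{k_s}$.
\item[(c)] The curve $C'=J^c$ has index $N$, and $y_k(C')=y_{ck}(C)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The fibre of $\prod_{i\ge0}J^{k_i}\to J^N$ over $\Lambda$ is $\prod_{i\ge1}J^{k_i}$. On it we have $\beta_{k_0}=-\sum_{i\ge1}\beta_{k_i}$. Now apply \eqref{eq:idempotent}.

(b) The isomorphism $(L,L')\mapsto(L\otimes L',L')$ and \eqref{eq:idempotent} give $y_jy_k=y_{j+k}y_k$. So the product depends only on the orbit of $(k_1,\dots,k_s)$ under elementary matrices, which generate $SL_s(\ZZ/N)$. By Euclid's algorithm we may assume that this vector is $(k,0,\dots,0)$. The matrix $\operatorname{diag}(c,c^{-1},1,\dots,1)$ multiplies it by $c$.

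(c) Since $\beta_c=0$, a Poincar\'e bundle defines an equivalence $\Psi:D^b(C')\to D^b(C)$. The index generates the group of values of the Euler form, so $C'$ has index $N$.

Define $\nu:\Pic^k_{C'/K}\to J^{ck}$ by $\nu(L)=\det\Psi(L)\otimes\det\Psi(\cO)^{-1}$. It is additive in $L$ and is the identity for $k=1$, so it is an isomorphism for every $k$. Over any extension $F$ of $K$, rank and determinant identify the Grothendieck group of coherent sheaves on either curve with $\ZZ\oplus\Pic$. In these coordinates $\Psi(0,L)=(k,\nu(L))$.

The functor $\Psi$ is an equivalence over both $F$ and $\overline F$. Hence an $F$-point $L$ is represented by a line bundle on $C'_F$ if and only if $\nu(L)$ is represented by one on $C_F$. By \eqref{eq:idempotent}, $\nu$ identifies the two classes $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:motivic}]
By \cite[Thm 2.5]{AKW}, every curve derived equivalent to $C$ is isomorphic to $J^a$ for some positive $a$ prime to $N$. We must show that $y_a=y_1$. For $j\in\ZZ/N$, put
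\[
g(j)=\sum_{k\in\ZZ/N}\psi(jk/N)\,y_k.
\]

Let $m$ divide $N$. By \eqref{eq:symmetry}, $\Omega(ma,N)=\Omega(m,N)$. Expand both sides by Proposition \ref{prop:expansion} and take the fibre over $\Lambda$. Lemma \ref{lem:y}(a) gives
\[
g(ma)-g(m)=\Theta(y),
\]
where $\Theta$ is a polynomial that depends only on $(a,m,N)$, and every monomial of $\Theta$ has degree at least two.

Apply this identity to the curve $J^c$, for a unit $c\in(\ZZ/N)^*$. By parts (b) and (c) of the lemma,
\[
g(mac^{-1})-g(mc^{-1})=\Theta(y),
\]
with the same right side for all $c$. The left sides sum to zero as $c$ runs over the units, so $\Theta(y)=0$. Every element of $\ZZ/N$ has the form $mc^{-1}$. Therefore
\begin{equation}\label{eq:invariant}
g(aj)=g(j)\qquad\text{for all }j\in\ZZ/N.
\end{equation}

Let $\lambda:\R(K)\to\QQ$ be any linear functional, and put $\delta_k=\lambda(y_{ak}-y_k)$. This is an even function on $\ZZ/N$ with sum zero. By \eqref{eq:invariant}, $\sum_k\psi(jk/N)\delta_k=0$ for all $j$. Substitute the Fourier series
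\[
\psi(t)=\frac16-\frac1{\pi^2}\sum_{l\ge1}\frac{\cos(2\pi lt)}{l^2}.
\]
Writing $\widehat\delta(j)=\sum_k\delta_k\cos(2\pi jk/N)$, we obtain
\[
\sum_{l\ge1}\frac{\widehat\delta(lj)}{l^2}=0\qquad\text{for all }j.
\]
Choose $j$ with $|\widehat\delta(j)|$ maximal. Then $|\widehat\delta(j)|\le(\pi^2/6-1)|\widehat\delta(j)|$, which forces $\widehat\delta=0$. Since $\delta$ is even, $\delta=0$. As $\lambda$ was arbitrary, $y_a=y_1$.
\end{proof}

\subsection{Step 5: Quantum connections}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:motivic}, the generic fibres have the same class in $\R(K)$. Proposition \ref{prop:measure} and Lemma \ref{lem:principal} give
\[
[\cH_X^{\mathrm{pr}}]=\At^{\mathrm{hor}}(X)=\At^{\mathrm{hor}}(X')=[\cH_{X'}^{\mathrm{pr}}].
\]
This is an equality of basis vectors, so $\cH_X^{\mathrm{pr}}\simeq\cH_{X'}^{\mathrm{pr}}$. The last assertion of Lemma \ref{lem:principal} gives the relatively minimal case.
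\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:derived}]
We reduce to generic fibres by the method of \cite{Toda}. Let $L=\cO(\pm K_X)$ be the semiample line bundle, and let $L'=\cO(\pm K_{X'})$ with the same sign. An equivalence commutes with Serre functors. It therefore preserves dimension and identifies the section rings of $L$ and $L'$. This identification is compatible with the natural transformations $s:A\to A\otimes L^m$ defined by sections; see \cite[Prop 6.1]{Huy} and \cite[\S4]{Toda}.

An object is supported on $\{s=0\}$ exactly when some power of this transformation vanishes on it. So the equivalence matches objects supported on corresponding zero loci. In particular, $L'$ is semiample. Both varieties then map to the Proj of the common section ring, which we call $B$. Their canonical classes are numerically trivial over $B$. The generic fibres are geometrically connected curves with torsion canonical bundle, so they have genus one.

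The derived category of the generic fibre is the Verdier quotient by the objects supported on $\{s=0\}$ for some nonzero $s$. The equivalence descends to these quotients. It is $K$-linear, because $K$ consists of ratios of sections. Theorem \ref{thm:main} now applies.

Finally, suppose that $K_X$ is nef of Iitaka dimension $n-1$. It is not big, so its numerical dimension is also $n-1$. It is then semiample by \cite{Kaw}.
\end{proof}

\end{document}
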